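# Twisted tensor products of Hadamard matrices, and Temperley–Lieb Hadamard subfactors of every index N ≥ 6

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Hadamard matrix* is a square complex matrix with unimodular entries and orthogonal rows. A Hadamard matrix $H$ of order $N$ defines an irreducible hyperfinite subfactor of index $N$. We write $P(H)$ for its standard invariant, and say that $H$ is *TL* if $P(H)$ is the Temperley–Lieb planar algebra.

Let $H,K$ be Hadamard matrices of orders $m,n$, and let $Q$ be an $m\times n$ matrix of phases. Their *twisted tensor product* [Di, Bu] is
$$(H\otimes_QK)_{(i,a),(j,b)}=H_{ij}Q_{ib}K_{ab}.$$

### Previous results

Burstein [Bu] proved that if $H$ and $K$ are Fourier matrices of abelian groups, then $H\otimes_QK$ gives a Bisch–Haagerup subfactor, and he determined its group. Banica and Bichon [BB] computed the corresponding quantum group for generic $Q$. For arbitrary factors, the quantum group is known to lie in a free wreath product [B17].

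The first TL examples of index greater than four are due to Bisch and Nicoara [BN1, BN2]. They treat Petrescu's matrix of order 7, and the following classes in orders $N>4$:

- real matrices with $N\equiv4\pmod 8$;
- matrices over $\mathbb Q(\mathrm i)$ with $N\equiv 2\pmod 4$;
- cube-root matrices with $3\mid N$ and $9\nmid N$;
- matrices congruent to $J-2I$ modulo an odd prime, where $J$ is the all-ones matrix.

They also treat generic members of some families of orders 6 and 7. Their criteria need special matrices, which are not known to exist in a general order.

### New results

We first remove the Fourier hypothesis from Burstein's computation for generic twists. Call $Q$ *generic* if its entries are algebraically independent over the field generated by the entries of $H$ and $K$.

Consider the complete bipartite graph whose vertices are the rows of $H$ and the columns of $K$. Section 3 identifies $P_k(H)\otimes P_k(K)$ with a space of functions on its closed walks of length $2k$. A walk is *balanced* if it crosses every edge equally often in both directions. Let $P_k^{\rm bal}$ be the subspace supported on balanced walks.

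**Theorem A.** *For arbitrary Hadamard matrices $H,K$ and every $Q$, we have $P^{\rm bal}\subseteq P(H\otimes_QK)$. Equality holds for generic $Q$.*

**Theorem B.** *Let $K$ be TL of order $n\ge4$. Then $P(H\otimes_QK)$ is the Bisch–Jones free product $P(H)*TL(\sqrt n)$ in each of the following cases:*

1. *$H$ is arbitrary and $Q$ is generic;*
2. *$H=F_m$ is the Fourier matrix of $\mathbb Z_m$, $Q_{ib}=1$ for $i\neq0$, and some $Q_{0b}/Q_{0b'}$ is not a root of unity.*

A further deformation of the matrices in case 2 is the main step in the following result.

**Theorem C.** *A TL Hadamard matrix of order $N\geq2$ exists if and only if $N=2$ or $N\ge6$.*

Thus every integer $N\ge6$ is the index of a Hadamard subfactor with principal graph $A_\infty$. Equivalently, $S_N^+$ is the quantum group of a Hadamard matrix. This settles [B11, Problem 5.9(3)] in every order. By Theorems B and C, every Fuss–Catalan planar algebra $TL(\sqrt{n_1})*\cdots*TL(\sqrt{n_r})$ with integers $n_j\geq 6$ also comes from a Hadamard matrix.

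To my knowledge, Theorems A, B and C are new. The idea of proving the TL property by congruences, used in Section 7, is due to Bisch and Nicoara.

## 2. Preliminaries

Let $H$ have order $N$, row set $X$ and column set $Y$. For functions on a finite set, write $(\xi,\eta)=\sum\xi\eta$ and $\langle\xi,\eta\rangle=\sum\xi\bar\eta$. For $y=(y_0,\dots,y_k)$ and $x\in X^k$, put
$$W_y(x)=W^H_y(x)=\prod_{r=1}^k\frac{H_{x_ry_r}}{H_{x_ry_{r-1}}}.$$
For fixed $y_0$, these functions form an orthogonal basis of $\mathbb C^{X^k}$, and each has squared norm $N^k$. Define
$$P_k(H)=\{\xi:\ (\xi,W_y)=0\text{ whenever }y_0\ne y_k\}.\tag{2.1}$$

Let $u_{xx'}\in M_N(\mathbb C)$ be the projection onto the entrywise ratio of rows $x$ and $x'$. The matrix $u$ is *magic*: each row and column consists of orthogonal projections with sum 1. We have
$$(u_{x_1x'_1}\cdots u_{x_kx'_k})_{y_0y_k}=N^{-k}\sum_{y_1,\dots,y_{k-1}}\overline{W_y(x)}\,W_y(x').$$
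Therefore $\xi\in P_k(H)$ if and only if
$$\sum_{x'}u_{x_1x'_1}\cdots u_{x_kx'_k}\,\xi(x')=\xi(x)1\qquad(x\in X^k).\tag{2.2}$$

These are Jones's flatness equations. By [J, §2.11], $P(H)$ is a planar $*$-subalgebra of the spin planar algebra, and it is the standard invariant of the Hadamard subfactor. See also [B11, BN2]. Other conventions give the dual or opposite planar algebra.

In particular, $P(H)$ is closed under cyclic rotation, tensor products, conjugation combined with reversal, summing out a variable, and identifying adjacent variables. It contains
$$TL_k=\operatorname{span}\{e_\sigma:\sigma\in NC(k)\}.$$
Here $NC(k)$ is the set of noncrossing partitions, and $e_\sigma$ is the indicator of the tuples constant on each block of $\sigma$. For $N\geq4$, the $e_\sigma$ form a basis of the fixed vectors of $S_N^+$ [B99].

The space $P_1(H)$ consists of constants. So planar contraction of $\xi,\eta\in P_k(H)$ gives
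$$\sum_{x:\,x_r=z}\xi(x)\overline{\eta(x)}=\frac1N\langle\xi,\eta\rangle\qquad\text{for all }r,z.\tag{2.3}$$

**Duality.** For $\xi\in P_k(H)$, put $\hat\xi(y_1,\dots,y_k)=(\xi,W_{(y_k,y_1,\dots,y_k)})$, and write $y_0=y_k$. Expand $\xi$ in the basis $\overline{W_y}$ with $y_0$ fixed, multiply by $H_{x_ky_0}/H_{x_0y_0}$, and sum over $y_0$. This gives
$$\sum_y\hat\xi(y)\,W^{H^T}_{(x_0,\dots,x_k)}(y_0,\dots,y_{k-1})=N^{k+1}\delta_{x_0x_k}\,\xi(x_1,\dots,x_k).\tag{2.4}$$
Thus $\xi\mapsto\hat\xi$ injects $P_k(H)$ into $P_k(H^T)$. By symmetry it is bijective. Summing out interval blocks one at a time gives
$$\hat e_\pi=N^{|\pi|}e_{\pi^*},\tag{2.5}$$
where $\pi^*$ is the Kreweras complement, with $y_r$ placed between $x_r$ and $x_{r+1}$.

**Families.** Suppose the entries of $H$ are Laurent monomials in some parameters. Considering minors of (2.1) shows that every $\dim P_k$ takes its minimum when the parameters are algebraically independent over the coefficient field. We will bound this minimum with the next lemma.

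**Lemma 2.1.** *Let $H(s)$ be a real-analytic family of Hadamard matrices, and fix $k$. There is a subspace $P_k^{\lim}\subseteq P_k(H(0))$ with the following properties.*

1. *$\dim P_k^{\lim}=\dim P_k(H(s))$ for small $s\neq0$.*
2. *Each of its elements is $\xi(0)$ for an analytic family $\xi(s)\in P_k(H(s))$.*
3. *Suppose an orthogonal decomposition $\mathbb C^Y=\bigoplus V_d$ reduces all entries of $u(0)$, with blocks $u^d$. Let $\Omega$ be the $(d,d')$ block of $u'(0)$, where $d\ne d'$. Then every $\xi\in P_k^{\lim}$ satisfies*
$$\sum_{x'}\xi(x')\sum_{r=1}^k u^d_{x_1x_1'}\cdots u^d_{x_{r-1}x_{r-1}'}\,\Omega_{x_rx_r'}\,u^{d'}_{x_{r+1}x_{r+1}'}\cdots u^{d'}_{x_kx_k'}=0.\tag{2.6}$$

*Proof.* For 1 and 2, put the system (2.1) in Smith normal form over the ring of convergent power series in $s$. For 3, differentiate (2.2) at $s=0$ and take the $(d,d')$ block. The terms containing $\xi'(0)$ are block diagonal, so they do not contribute. ∎

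## 3. Proof of Theorem A

Write $L=H\otimes_QK$. Let $R$ be the row set of $H$, and $Z$ the column set of $K$. For tuples of indices we have
$$W^L_{(j,b)}(i,a)=W^H_j(i)\,\mathbf Q(i,b)\,W^K_b(a),\qquad \mathbf Q(i,b)=\prod_r\frac{Q_{i_rb_r}}{Q_{i_rb_{r-1}}}.$$

The $W^H_j$ span $\mathbb C^{R^k}$. So the equations (2.1) for $L$ with $b_0\ne b_k$ say exactly that $\xi(i,\cdot)\in P_k(K)$ for every $i$. For such $\xi$, put $\tilde\xi(i,\cdot)=\widehat{\xi(i,\cdot)}$. The remaining equations say that $\mathbf Q(\cdot,b)\tilde\xi(\cdot,b)\in P_k(H)$ for every $b$. Hence $\xi\mapsto\tilde\xi$ identifies $P_k(L)$ with
$$V\cap\mathbf Q^{-1}V',\qquad V=\mathbb C^{R^k}\otimes P_k(K^T),\quad V'=P_k(H)\otimes\mathbb C^{Z^k}.\tag{3.1}$$

View $(i,b)$ as the closed walk $b_0,i_1,b_1,\dots,i_k,b_k=b_0$. Its net flow along the edge $(\gamma,\beta)$ is
$$h_{i,b}(\gamma,\beta)=\#\{r:i_r=\gamma,\ b_r=\beta\}-\#\{r:i_r=\gamma,\ b_{r-1}=\beta\}.$$
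By definition, $P_k^{\rm bal}$ consists of the $\xi\in P_k(H)\otimes P_k(K)$ for which $\tilde\xi$ is supported where $h_{i,b}=0$. Since $\mathbf Q(i,b)=\prod Q_{\gamma\beta}^{\,h_{i,b}(\gamma,\beta)}$, (3.1) gives $P_k^{\rm bal}\subseteq P_k(L)$ for every $Q$.

For the converse, choose real numbers $c_{\gamma\beta}$ that are linearly independent over $\mathbb Q$. Consider the family $Q_{\gamma\beta}(s)=e^{\mathrm isc_{\gamma\beta}}$. Then $\mathbf Q=e^{\mathrm isC}$, where
$$C(i,b)=\sum_r(c_{i_rb_r}-c_{i_rb_{r-1}}).$$
The function $C$ vanishes exactly on the balanced walks.

Take $\xi(s)$ as in Lemma 2.1, and put $\zeta(s)=\tilde\xi(s)$ and $\zeta=\zeta(0)\in V\cap V'$. Differentiating the conditions $\zeta(s)\in V$ and $e^{\mathrm isC}\zeta(s)\in V'$ gives
$$C\zeta\in V+V'.$$
We show that $C\zeta$ is orthogonal to both spaces.

Let $\eta\in V$, and fix $i$ in the sum $\langle C\zeta,\eta\rangle$. By (2.3) for $K^T$, both $c_{i_rb_r}$ and $c_{i_rb_{r-1}}$ may be replaced by the mean of row $i_r$ of $c$. They then cancel.

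Let $\eta\in V'$, and fix $b$. By (2.3) for $H$, we may replace $C$ by $\sum_r(\mu_{b_r}-\mu_{b_{r-1}})=0$, where $\mu_\beta$ is the mean of column $\beta$ of $c$.

Therefore $C\zeta=0$, so $P_k^{\lim}\subseteq P_k^{\rm bal}$. The minimum of $\dim P_k(L)$ over all $Q$ is thus $\dim P_k^{\rm bal}$, and generic $Q$ attains it. ∎

**Remark.** For Fourier matrices of groups $G,G'$, the space $P^{\rm bal}_k$ has a basis indexed by balanced walks modulo translation. The fundamental group of the graph is the commutator subgroup $N_1$ of $G*G'$, and balanced walks represent the elements of $[N_1,N_1]$. This recovers Burstein's generic group $(G*G')/[N_1,N_1]$.

## 4. An independence lemma

Let $U_l$ be the space of functions on $X^l$ that satisfy two conditions: they vanish whenever $x_r=x_{r+1}$ for some $r<l$, and their sum over any one variable is zero. Write $e_a$ for the standard basis of $\mathbb C^X$. A *cube* is a tensor
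$$\kappa=(e_{a_1}-e_{b_1})\otimes\cdots\otimes(e_{a_l}-e_{b_l}),\qquad a_r\neq b_r,$$
in which consecutive pairs $\{a_r,b_r\}$ are disjoint. Cubes lie in $U_l$. We write $\kappa^{\rm rev}$ for the reversed cube.

Now let $X$ be a disjoint union of sets $X_\gamma$, each of size $n\geq4$, and call the indices $\gamma$ *colours*. For a word $w$ of $l$ colours, let $\mathcal F_w$ be the space of functions supported on $X_{w_1}\times\dots\times X_{w_l}$. Put $U_w=\mathcal F_w\cap U_l$, and let $f_w$ be the orthogonal projection onto $U_w$.

In a noncrossing partition, a block *encloses* another block if the latter lies between two of its elements. A *half diagram of type $w$* is a partition in $NC(k)$ with coloured blocks, of which $l$ are marked. We require that no marked block is enclosed by any block, and that the colours of the marked blocks spell $w$ from left to right.

A half diagram $D$ defines a map $D:\mathcal F_w\to\mathbb C^{X^k}$ as follows. If $x$ is constant on each block, with a value of that block's colour, then $(D\tau)(x)$ is $\tau$ evaluated at the values on the marked blocks. Otherwise $(D\tau)(x)=0$.

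**Lemma 4.1.** *Let $E$ be a finite-dimensional vector space. For each $D$ in a set of half diagrams on $k$ points, let $\tau_D\in \mathcal F_{w(D)}\otimes E$ satisfy $f_{w(D)}\tau_D\neq0$. Then the vectors $D\tau_D$ are linearly independent.*

*Proof.* We use the following standard facts about the free product of the quantum groups $S^+(X_\gamma)$ [B99, W].

- The maps given by coloured noncrossing partitions are linearly independent, and they span the intertwiners.
- The $U_w$ are irreducible and pairwise inequivalent.
- $\mathcal F_w\ominus U_w$ is a sum of copies of spaces $U_{w'}$ with $|w'|<|w|$.
- $1-f_w$ is a combination of partitions with fewer than $|w|$ through blocks. Indeed, $f_w$ is the tensor product of the Jones–Wenzl projections for the maximal one-colour runs of $w$.

Suppose $\sum a_DD\tau_D=0$ is a nontrivial relation. Choose a longest type $w$ that occurs with a nonzero coefficient. Projection onto the $U_w$-isotypic component gives
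$$\sum_{w(D)=w}a_DDf_w\tau_D=0.$$
Each $Df_w$ equals $D$ plus partitions with fewer through blocks. So the intertwiners $D|_{U_w}$ are linearly independent. By Schur's lemma they define an injective map $\bigoplus_DU_w\to\mathbb C^{X^k}$. Hence $a_Df_w\tau_D=0$ for every $D$ of type $w$, a contradiction. ∎

We will use the following half diagrams. A block $B=\{r_1<\dots<r_h\}$ of $\sigma\in NC(k)$ has one *outer side* and $h-1$ *inner sides* $(r_\nu,r_{\nu+1})$. For a side $\mathfrak s$ of $B$, form $D(\sigma,\mathfrak s)$ as follows.

- Cut every block enclosing $B$ into its parts to the left and right of $B$, and mark both parts.
- If $\mathfrak s$ is outer, mark $B$.
- If $\mathfrak s=(r_\nu,r_{\nu+1})$ is inner, cut $B$ between these points and mark both parts.

We recover $(\sigma,\mathfrak s)$ by joining the first marked block to the last, the second to the second last, and so on. Thus distinct pairs give distinct half diagrams.

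**Corollary 4.2.** *Let $c$ be a nonconstant function on a set of size $n\ge4$. The functions $c(x_B)e_\sigma(x)$, for $\sigma\in NC(k)$ and $B\in\sigma$, are linearly independent. Here $x_B$ is the common value of $x$ on $B$.*

*Proof.* Use one colour, and let $\mathfrak s$ be the outer side of $B$. The function in question is $D(\sigma,\mathfrak s)\tau$, where
$$\tau(z_1,\dots,z_j,z,z_j',\dots,z_1')=c(z)\prod_r\delta_{z_rz_r'}.$$
Choose $a,b$ with $c(a)\ne c(b)$. Pairing $\tau$ with a cube $\kappa\otimes(e_a-e_b)\otimes\kappa^{\rm rev}$ gives $2^j(c(a)-c(b))\ne0$. So Lemma 4.1 applies. ∎

## 5. Proof of Theorem B

**Step 1: $P(H\otimes_QK)=P^{\rm bal}$.** In case 1 this is Theorem A.

In case 2, put $f(\beta)=Q_{0\beta}$, and let $\zeta$ belong to the space (3.1). The space $P_k(F_m)$ consists of the functions invariant under simultaneous translation. Hence
$$\mathbf Q(i,b)\zeta(i,b)=\mathbf Q(i-\gamma,b)\zeta(i-\gamma,b)\qquad(\gamma\in\mathbb Z_m).$$
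Since $K^T$ is TL, $\zeta$ is invariant under $S_n$ acting on the values of $b$.

Suppose $\zeta(i,b)\ne0$, and put $\mu(\beta)=h_{i,b}(0,\beta)-h_{i,b}(\gamma,\beta)$. It follows that $\prod_\beta f(g\beta)^{\mu(\beta)}$ is independent of $g\in S_n$. Some ratio of two values of $f$ has infinite order. Comparing permutations that differ by a transposition therefore shows that $\mu$ is constant.

The rows of $h_{i,b}$ sum to zero, so $\mu=0$. Thus all rows of $h_{i,b}$ coincide. Its columns also sum to zero, so $h_{i,b}=0$. Hence $\zeta$ is supported on balanced walks, and $\zeta=\mathbf Q\zeta\in V\cap V'$.

**Step 2: computation of $P^{\rm bal}$.** Let $P_k(H)^\pi$ consist of the elements of $P_k(H)$ supported on tuples constant on the blocks of $\pi$. We claim that
$$P_k^{\rm bal}=\bigoplus_{\pi\in NC(k)}P_k(H)^\pi\otimes e_\pi.\tag{5.1}$$

For a fixed $i\in R^k$ and a set $B$ of positions, put $\lambda(B)=\sum_{r\in B}(e_{i_r}-e_{i_{r+1}})\in\mathbb Z^R$, with cyclic indices. Then
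$$\lambda(B)=0\ \text{ for all }B\in\pi^*\iff i\text{ is constant on the blocks of }\pi.\tag{5.2}$$
Indeed, $\pi$ is generated by the relations $r+1\sim r'$, where $r'$ is the cyclic successor of $r$ in its block of $\pi^*$. This proves the implication from right to left. For the other implication, an interval block $[p,q]$ of $\pi^*$ contributes only the relation $q+1\sim p$, and $\lambda([p,q])=e_{i_p}-e_{i_{q+1}}$. Delete this block, merge positions $p$ and $q+1$, and use induction.

Write $\xi=\sum_\pi\alpha_\pi\otimes e_\pi$ with $\alpha_\pi\in P_k(H)$. By (2.5),
$$\tilde\xi(i,b)=\sum_\pi n^{|\pi|}\alpha_\pi(i)e_{\pi^*}(b).$$
So $\tilde\xi$ is supported on balanced walks exactly when
$$\sum_\pi n^{|\pi|}\alpha_\pi(i)\sum_{B\in\pi^*}\lambda(B)\,c(b_B)\,e_{\pi^*}(b)=0$$
for all $i,b$ and all functions $c$ on $Z$. By Corollary 4.2, this means that $\alpha_\pi(i)\lambda(B)=0$ for all $i$, all $\pi$ and all $B\in\pi^*$. Now (5.2) gives (5.1).

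**Step 3: identification with the free product.** The free product is the planar subalgebra of $P(H)\otimes TL$ generated by two kinds of elements [BJ, TW]. These are $\alpha\otimes1$ with $\alpha\in P_k(H)$, and $e_{1_k}\otimes\beta$ with $\beta\in TL_k$, where $1_k$ is the one-block partition. Both kinds lie in (5.1), which is a planar algebra by Step 1.

Conversely, let $\alpha\in P_k(H)^\pi$. We show by induction on $k$ that $\alpha\otimes e_\pi$ lies in the free product. This is clear if all blocks of $\pi$ are singletons. Otherwise, rotate so that $k$ and some $l<k$ lie in the same block.

The right side of (2.4) for $\alpha$ then vanishes whenever $x_0\ne x_l$. The functions $W^{H^T}_{(x_l,\dots,x_k)}$ form a basis for fixed $x_l$. So every slice of $\hat\alpha$ in the variables $y_0,\dots,y_{l-1}$ lies in $P_l(H^T)$. Contracting with an orthonormal basis of that space shows that $\hat\alpha\in P_l(H^T)\otimes P_{k-l}(H^T)$. Applying (2.4) again gives
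$$\alpha(i)=\delta_{i_li_k}\sum_\nu\alpha'_\nu(i_1,\dots,i_l)\,\alpha''_\nu(i_{l+1},\dots,i_k),$$
with $\alpha'_\nu\in P_l(H)$ and $\alpha''_\nu\in P_{k-l}(H)$.

By singular value decomposition, we may take each of these two families to consist of nonzero orthogonal vectors. By (2.3), each factor is then a multiple of the contraction of $\alpha$ with its partner. So the factors satisfy the support conditions for the restrictions $\pi',\pi''$ of $\pi$ to the two intervals. Thus $\alpha\otimes e_\pi$ is a sum of planar gluings of $\alpha'_\nu\otimes e_{\pi'}$ and $\alpha''_\nu\otimes e_{\pi''}$, and induction applies. ∎

## 6. Multiplying the order

Call $H$ *good* if it is TL and some cross ratio $H_{xy}H_{x'y'}/(H_{xy'}H_{x'y})$ is not a root of unity.

**Theorem 6.1.** *If there is a good matrix of order $n\geq4$, then there is a good matrix of order $mn$ for every $m\ge2$.*

*Proof.* Let $K$ be good. After rescaling columns and relabelling rows, row 0 consists of ones and some $K_{1b}/K_{1b'}$ is not a root of unity.

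Form $K^{(0)}$ by dividing each column $b$ of $K$ by $K_{1b}$ and then exchanging rows 0 and 1. Put $K^{(i)}=K$ for $0\ne i\in\mathbb Z_m$. Row 0 of every $K^{(i)}$ consists of ones. With $\omega=e^{2\pi\mathrm i/m}$ and $|t|=1$, define
$$L(t)_{(i,a),(j,b)}=\omega^{ij}K^{(i)}_{ab}\cdot\begin{cases}t&\text{if }a=0\text{ and }j=0,\\1&\text{otherwise.}\end{cases}$$

The rows of $L(1)$ with $a=0$ span the functions of $j$ alone, and the factor $t$ acts unitarily on that span. So $L(t)$ is Hadamard. This is a form of *switching*; compare [Or, Sz1].

We show that $L(t)$ is good whenever $t$ is transcendental over the field generated by $\omega$ and the entries of $K$. One of its cross ratios is $t$. It therefore suffices to prove $P_k^{\lim}\subseteq TL_k$ for the family $L(e^{\mathrm is})$.

**The base point.** Give row $(i,a)$ the colour $i$. For $\sigma\in NC(k)$ and a colouring $\gamma:\sigma\to\mathbb Z_m$, let $e_{\sigma,\gamma}$ be the indicator of the tuples constant on each block $B$ with value in $X_{\gamma(B)}$.

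Up to exchanging two rows of colour 0, $L(1)$ is a matrix from case 2 of Theorem B. By (5.1), every $\xi\in P_k^{\lim}$ has the form
$$\xi=\sum_{\sigma,\gamma}a(\sigma,\gamma)\,e_{\sigma,\gamma}.$$
Since $\sum_\gamma e_{\sigma,\gamma}=e_\sigma$, it is enough to show that $a(\sigma,\gamma)$ is independent of $\gamma$.

**The first-order equation.** For $x=(i,a)$, let $k_x$ be row $a$ of $K^{(i)}$, and let $\rho_x=\delta_{a0}$. Let $p_{xx'}\in M_n(\mathbb C)$ be the projection onto $k_x/k_{x'}$.

The subspaces $V_d=(\omega^{dj})_j\otimes\mathbb C^n$ reduce $u(0)$. The blocks are the magic matrices $u^d_{xx'}=\delta_{i,i'+d}\,p_{xx'}$. If $E$ is the projection onto the columns with $j=0$, then
$$u'_{xx'}(0)=\mathrm i(\rho_x-\rho_{x'})[E,u_{xx'}(0)].$$
Every block of $E$ is the scalar $1/m$. So, up to a nonzero scalar, the $(1,0)$ block of $u'(0)$ is
$$\Omega_{xx'}=(\rho_x-\rho_{x'})(u^1_{xx'}-u^0_{xx'}).$$

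Put
$$\psi_x=\operatorname{Proj}(1/k_x)-\rho_x1,\qquad \phi_x=\rho_x1-\operatorname{Proj}(k_x).$$
For every $i$ we have $\operatorname{Proj}(1/k_{x'})=p_{(i,0),x'}$. Hence $\psi_{x'}p_{xx'}=p_{xx'}\psi_{x'}=(\rho_x-\rho_{x'})p_{xx'}$. It follows that
$$\Omega_{xx'}=u^1_{xx'}\psi_{x'}-\psi_{x'}u^0_{xx'},\tag{6.1}$$
$$\sum_{x'\in X_c}u^d_{xx'}\psi_{x'}=\sum_{x'\in X_c}\psi_{x'}u^d_{xx'}=1_{X_{c+d}}(x)\,\phi_x.\tag{6.2}$$

**Expansion by sides.** Substitute $e_{\sigma,\gamma}$ and (6.1) into the left side of (2.6). This gives $2k$ terms. In each term, $\psi_{x'_r}$ is inserted just after position $r$ with sign $+$, or just before position $r$ with sign $-$. The factors to the left of the insertion are $u^1$, and those to the right are $u^0$.

Group the terms by the sides of each block $B=\{r_1<\dots<r_h\}$.

- The outer side gets the insertions before $r_1$ and after $r_h$. The blocks *under* this side are $B$ and all blocks enclosed by $B$.
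- The inner side $(r_\nu,r_{\nu+1})$ gets the insertions after $r_\nu$ and before $r_{\nu+1}$. The blocks *under* it are those strictly between these two points.

The two terms belonging to a side $\mathfrak s$ have opposite signs. Let $T(\sigma,\mathfrak s,\gamma)$ be the term with the earlier insertion, without its sign. Let $1_{\mathfrak s}$ be the indicator of the blocks under $\mathfrak s$.

To evaluate a term, sum out the blocks lying wholly on one side of the insertion, innermost first. By the magic relations, such a block $B'\ne B$ contributes the indicator that $x$ is constant on $B'$ with a specified colour. That colour is $\gamma(B')+1$ on the left and $\gamma(B')$ on the right. For an outer side, (6.2) shows that $B$ contributes the same kind of indicator, multiplied by $\phi_{x_B}$. The factors in each half of a remaining block collapse to a single factor.

This has two consequences. First, the term with the later insertion is $T(\sigma,\mathfrak s,\gamma+1_{\mathfrak s})$, because exactly the blocks under $\mathfrak s$ pass from right to left.

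Second, $T(\sigma,\mathfrak s,\gamma)=D\tau$. Here $D$ is $D(\sigma,\mathfrak s)$, coloured by $\gamma+1$ to the left of the earlier insertion and by $\gamma$ to the right. In particular, $D$ determines $(\sigma,\mathfrak s,\gamma)$. The $M_n(\mathbb C)$-valued function $\tau$ is
$$\tau=\sum_{v\in X_{\gamma_1}\times\dots\times X_{\gamma_j}}u^1_{z_1v_1}\cdots u^1_{z_jv_j}\;M\;u^0_{z_j'v_j}\cdots u^0_{z_1'v_1},\tag{6.3}$$
where $\gamma_1,\dots,\gamma_j$ are the colours of the cut blocks, outermost first. For an inner side, $M=\psi_{v_j}$. For an outer side there is an additional middle variable $z$, of colour $c=\gamma(B)$, and $M=\phi_z$.

**Independence of the terms.** Let $w$ be the type of $D$. We verify that $f_w\tau\ne0$.

The variables $z_j$ and $z_j'$ have the different colours $\gamma_j+1$ and $\gamma_j$. So we can divide the variables into a left group containing the $z_r$ and a right group containing the $z_r'$, in such a way that the colours at the junction differ. The middle variable, if present, joins whichever group achieves this. If $j=0$, either choice is allowed. Then $f_w=f_{w'}\otimes f_{w''}$, where $w',w''$ are the colour words of the two groups.

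On matrix-valued functions, define an operator $\Lambda$ in the left variables and an operator $\Lambda'$ in the right variables by
$$(\Lambda G)(z)=\sum_vu^1_{z_1v_1}\cdots u^1_{z_lv_l}\,G(v),\qquad (\Lambda'G)(z)=\sum_vG(v)\,u^0_{z_1v_1}\cdots u^0_{z_lv_l}.$$
In each formula, $z_1,\dots,z_l$ denote the variables of the relevant group in order. Both operators are injective, because a magic matrix satisfies
$$\sum_z u_{z_lv'_l}\cdots u_{z_1v'_1}\,u_{z_1v_1}\cdots u_{z_lv_l}=\sum_z u_{z_1v_1}\cdots u_{z_lv_l}\,u_{z_lv'_l}\cdots u_{z_1v'_1}=\delta_{vv'}1.$$
They intertwine coloured noncrossing partition maps in their own variables, with $\Lambda$ shifting all colours by 1. In particular, they intertwine the projections $f$.

By (6.2) and (6.3), $\tau=\Lambda\Lambda'\tau_0$. On the appropriate colour classes, $\tau_0$ is given by
$$\tau_0=\psi_{v_j}\prod_r\delta_{v_rv_r'}\quad\text{(inner side)},\qquad \tau_0=\psi_v\prod_r\delta_{v_rv_r'}\quad\text{(outer side)},$$
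where $v$ is the middle variable. It therefore suffices to find a tensor product of two cubes, one for each group, that pairs nontrivially with $\tau_0$.

Choose distinct $x,x'$ in the colour class of the argument of $\psi$, with $\rho_x=\rho_{x'}=0$. Then $\psi_x$ and $\psi_{x'}$ are orthogonal rank-one projections.

- For an inner side, pair with $\kappa\otimes\kappa^{\rm rev}$, where $\kappa$ has last pair $\{x,x'\}$. The result is $2^{j-1}(\psi_x+\psi_{x'})\neq0$.
- For an outer side, pair with a cube $\kappa\otimes(e_x-e_{x'})\otimes\kappa^{\rm rev}$. The result is $2^j(\psi_x-\psi_{x'})\neq0$.

Cubes of the required colours exist because $n\geq4$. By Lemma 4.1, the $T(\sigma,\mathfrak s,\gamma)$ are linearly independent.

**Conclusion.** Equation (2.6) now reads
$$\sum_{\sigma,\mathfrak s,\gamma}\pm\,a(\sigma,\gamma)\big(T(\sigma,\mathfrak s,\gamma)-T(\sigma,\mathfrak s,\gamma+1_{\mathfrak s})\big)=0,$$
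with signs independent of $\gamma$. Hence $a(\sigma,\gamma+1_{\mathfrak s})=a(\sigma,\gamma)$ for every side $\mathfrak s$.

For outer sides, the vectors $1_{\mathfrak s}$ are unitriangular with respect to enclosure. They therefore generate the group of all colourings $\sigma\to\mathbb Z_m$. So $a(\sigma,\gamma)$ is independent of $\gamma$. ∎

## 7. Prime orders and five small orders

We need an integral spanning statement for the uncoloured spaces $U_k$.

**Lemma 7.1.** *If $|X|\ge6$, then for any commutative ring $\mathcal O$, the module $U_k(\mathcal O)$ is spanned by cubes.*

*Proof.* We prove a stronger statement by induction on $k$. If $|T|\le2$, then an element supported on words whose last letter is outside $T$ is a combination of cubes whose last pair avoids $T$. This is clear for $k=1$.

For $k\geq2$, write $v=\sum_{z\in S}v_z\otimes e_z$, where initially $S=X\setminus T$. Then $\sum v_z=0$. Also each $v_z$ lies in $U_{k-1}(\mathcal O)$ and is supported on words not ending in $z$.

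Suppose $S$ contains three distinct letters $z,z',z''$. By induction, $v_z$ is a combination of cubes whose last pair avoids $z$. If a last pair is $\{z',z''\}$, split it using
$$e_{z'}-e_{z''}=(e_{z'}-e_a)+(e_a-e_{z''}).$$
Here $a$ is chosen outside $\{z,z',z''\}$ and outside the preceding pair, which is possible because $|X|\geq6$.

Each cube $\kappa$ in $v_z$ now has a last pair avoiding $z$ and at least one of $z',z''$. Subtracting multiples of the cubes $\kappa\otimes(e_z-e_{z'})$ or $\kappa\otimes(e_z-e_{z''})$ removes $z$ from $S$.

Eventually $S=\{z,z'\}$ and $v=v_z\otimes(e_z-e_{z'})$. Since $v_z=-v_{z'}$, induction applies to $v_z$ with $T=\{z,z'\}$. ∎

Part (a) of the next proposition is due to Bisch and Nicoara [BN2], and we give a different, short proof. Part (b) contains their real, Gaussian and cube-root criteria, and also applies to the design matrices needed below.

**Proposition 7.2.** *Let $H$ have order $N\ge6$. Suppose its entries are units of a discrete valuation ring $\mathcal O\subset\mathbb C$ with maximal ideal $\mathfrak p$. Then $H$ is TL if either*

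*(a) $2\notin\mathfrak p$ and $H\equiv2I-J\pmod{\mathfrak p}$, or*

*(b) $\varpi=\sqrt N$ lies in $\mathfrak p$, and $H\equiv J\pmod{\varpi\mathcal O}$.*

*Proof.* Let $\mathcal I_k$ be the complex span of the $W_y$ with $y_0\ne y_k$. It suffices to show that $U_k\subseteq\mathcal I_k$ for every $k\geq1$.

To see this, suppose $k$ is minimal with $P_k(H)\ne TL_k$, and take $0\neq\xi\in P_k(H)\ominus TL_k$. Summing out a variable of $\xi$, or identifying two adjacent variables, gives an element of $TL_{k-1}$ orthogonal to $TL_{k-1}$. Hence $\xi\in U_k$. Then $\bar\xi\in U_k\subseteq\mathcal I_k$, so $(\xi,\bar\xi)=0$, a contradiction.

By Nakayama's lemma, it is therefore enough to show that $\mathcal I_k\cap U_k(\mathcal O)$ generates $U_k(\mathcal O)$ modulo $\mathfrak p$.

For a function $v$ on $Y^k$, put $\Phi_{y_0}v=\sum_yv(y)W_{(y_0,y)}$. If $\kappa'$ is a cube of length $k-1$, then
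$$\Phi_{y_0}(\kappa'\otimes e_z)(x)=\frac{H_{x_kz}}{H_{x_1y_0}}\prod_{r<k}\left(\frac{H_{x_ra_r}}{H_{x_{r+1}a_r}}-\frac{H_{x_rb_r}}{H_{x_{r+1}b_r}}\right).\tag{7.1}$$

Call $v$ *elementary* if it is a cube, or has the form $\kappa'\otimes e_z$ with $z$ outside the last pair of $\kappa'$. Call $y_0$ *admissible* for $v$ if it is neither the first nor the last letter of any word in the support of $v$. For elementary $v$ this excludes at most four letters.

For elementary $v$ and admissible $y_0$, we have
$$\Phi_{y_0}v\in\mathcal I_k\cap U_k.\tag{7.2}$$
Membership in $\mathcal I_k$ is immediate. Vanishing at $x_r=x_{r+1}$ follows from (7.1). The sum over $x_r$ vanishes because $y_{r-1}\ne y_r$ in every term.

*(a)* Let $\kappa$ be a cube, and take $y_0$ admissible. Every $W_y$ occurring in $\Phi_{y_0}\kappa$ is congruent to
$$\bigotimes_r(1-2e_{y_r}-2e_{y_{r-1}}).$$
Expand this product and sum against $\kappa$. A term survives only if it depends on all of $y_1,\dots,y_k$. The only such term is $\bigotimes_r(-2e_{y_r})$. So $\Phi_{y_0}\kappa\equiv(-2)^k\kappa$, and Lemma 7.1 finishes the proof.

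*(b)* Rescale the columns so that one row consists of ones. The hypothesis is preserved, and now $\sum_yH_{xy}^{-1}\in\{0,N\}$ for every $x$.

Let $\xi=\bigotimes(e_{a_r}-e_{b_r})$ be a cube on $X^k$, and fix $y_0$. Orthogonal expansion gives $\xi=\varpi^{-k}\Phi_{y_0}v$, where
$$v(y)=\prod_{r=1}^k\frac1\varpi\left(\frac{H_{a_ry_{r-1}}}{H_{a_ry_r}}-\frac{H_{b_ry_{r-1}}}{H_{b_ry_r}}\right)\in\mathcal O.$$

The function $v$ vanishes when two adjacent letters agree. Its sum over $y_r$ vanishes for $r<k$, by row orthogonality and disjointness of consecutive pairs. Its sum over $y_k$ is divisible by $N/\varpi=\varpi$, and so lies in $\varpi U_{k-1}(\mathcal O)$.

Apply Lemma 7.1 to this last sum. Subtracting an $\mathcal O$-combination of elementary functions of the form $\kappa'\otimes e_z$, each multiplied by $\varpi$, we move $v$ into $U_k(\mathcal O)$. Apply the lemma again. It follows that $\xi$ is an $\mathcal O$-combination of functions
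$$\varpi^{-k}\Phi_{y_0}\kappa\qquad\text{and}\qquad\varpi^{1-k}\Phi_{y_0}(\kappa'\otimes e_z),$$
with elementary arguments. By (7.1), all of these are $\mathcal O$-valued.

In each of them, replace $y_0$ by an admissible letter $y_0'$. This multiplies the function by $H_{x_1y_0}/H_{x_1y_0'}\equiv1\pmod{\mathfrak p}$. By (7.2), the new function lies in $\mathcal I_k\cap U_k(\mathcal O)$. So every cube is congruent to an element of that module, as required. ∎

**Corollary 7.3.** *Good matrices exist in every prime order $N\ge7$, and in orders $6,9,10,15,25$.*

*Proof.* We use known matrices [Bj, MW, Sz1, Sz2]. In each case $\mathcal O$ is the localization, at the indicated prime, of the integers of a sufficiently large number field.

*Orders $N=4h-1\geq7$, with $N$ prime or $N=15$.* Let $A$ be the incidence matrix of a symmetric $(4h-1,2h-1,h-1)$ design. Take the Paley design for prime $N$, and the points and planes of $PG(3,2)$ for $N=15$.

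The ratio of two distinct rows of $H=J+(t-1)A$ takes the values $1,t,t^{-1}$ with multiplicities $2h-1,h,h$. So $H$ is Hadamard when $t+t^{-1}=-2+1/h$. This number is not an algebraic integer, so the cross ratio $t$ is not a root of unity.

At a prime dividing $N$, both $h$ and $t$ are units, and $(t-1)^2=-tN/h$. Part (b) applies.

*Prime powers $q\equiv1\pmod4$ with $q\ge9$.* Let $\chi$ be the quadratic character of $\mathbb F_q$. Put $H_{xy}=t^{\chi(x-y)}$, where $t=c+\mathrm i\sqrt{1-c^2}$ and $c=1/(1+\sqrt q)$.

The symmetric matrix $S=(\chi(x-y))$ satisfies $S^2=qI-J$ and $SJ=0$. So the off-diagonal entries of $HH^*$ equal $(q-1)c^2+2c-1=0$.

The number $t+t^{-1}=2c$ is either a rational number in $(0,1)$ or a quadratic number of norm $4/(1-q)$. It is not an algebraic integer, so the cross ratio $t^2$ is not a root of unity.

Choose a prime dividing the nonunit $2+\sqrt q$. It is odd, since it divides $q-4$. Modulo this prime $t+t^{-1}\equiv-2$, so $t\equiv-1$. Part (a) applies.

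*Orders 6 and 10.* Take a symmetric Paley conference matrix $C$, with first two rows normalized to $(0,1,\mathbf 1)$ and $(1,0,\varepsilon)$. Let $C_0$ be the block obtained by deleting the first two rows and columns. Let $X_\pm$ be the sets where $\varepsilon=\pm1$. Orthogonality gives
$$C_01_{X_\pm}=\mp1_{X_\pm},\qquad C_0^2=(N-1)I-2(J_{X_+}\oplus J_{X_-}).$$

Let $\Theta$ be diagonal, equal to $t=(3+4\mathrm i)/5$ on $X_+$ and to 1 on $X_-$. Both identities are preserved when $C_0$ is replaced by $\Theta C_0\Theta^{-1}$. The resulting Hermitian matrix $C_t$ therefore satisfies $C_t^2=(N-1)I$, and $C_t+\mathrm iI$ is Hadamard.

This matrix has a cross ratio $\pm t$, which is not a root of unity. At a prime above 2, all its entries are congruent to 1 modulo $1+\mathrm i$, and $1+\mathrm i$ is an associate of $\sqrt N$. Part (b) applies, as does the Gaussian criterion of [BN2]. ∎

## 8. Order eight

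For this order we quote two theorems on quantum permutation groups.

- There is no quantum group strictly between $S_5$ and $S_5^+$ [B21, Theorem 7.10].
- For $N\ge5$, the quantum group $S_N^+$ is topologically generated by $S_N$ and $S_{N-1}^+$. That is, a tensor fixed by both is fixed by $S_N^+$ [BCF, Theorem 3.3].

**Proposition 8.1.** *There is a good matrix of order 8.*

*Proof.* Let $X=Y=\mathbb F_2^3$. Let $\rho_1,\rho_2,\rho_3$ be the indicators of the pairwise disjoint edges $(*,0,1)$, $(1,*,0)$ and $(0,1,*)$. Put
$$H(t)_{xy}=(-1)^{x\cdot y}\;t^{\sum_\nu\rho_\nu(x)(-1)^{y_\nu}}.$$
Multiplication by a unimodular function of $y_\nu$ preserves the span of the two Fourier rows on the $\nu$-th edge. So $H(t)$ is Hadamard for $|t|=1$. It has a cross ratio $\pm t^2$. It suffices to prove $P_k^{\lim}\subseteq TL_k$ for $t=e^{\mathrm is}$, since $H(t)$ is then good for transcendental $t$.

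Let $\xi\in P_k^{\lim}$. For an involution $g$ of $X$ and a $g$-invariant function $\chi$, viewed as a diagonal matrix, put
$$\Delta(g,\chi)=\sum_rg^{\otimes(r-1)}\otimes(1-g)\chi\otimes1^{\otimes(k-r)}.$$

In the basis of characters, the blocks of $u(0)$ are the translations $T_d$, and these fix $\xi$. Let $g=T_{d_\nu}$, where $d_\nu$ is the $\nu$-th basis vector. The $(d+d_\nu,d)$ block of $u'(0)$ is
$$\mathrm i\,[\rho_\nu,(1-g)T_d]=\mathrm i\,(1-g)(\rho_\nu-T_d\rho_\nu T_d)\,T_d.$$
So (2.6) gives $\Delta(g,\rho_\nu-T_d\rho_\nu T_d)\xi=0$. Also $\Delta(g,1)=1-g^{\otimes k}$ kills $\xi$. By linearity,
$$\Delta(g,\chi)\xi=0\quad\text{for every $g$-invariant }\chi.\tag{8.1}$$

We now interpret (8.1) for an arbitrary involution $g$. Use the basis of $\mathbb C^X$ consisting of the orbit sums of $g$ and one difference $e_x-e_{gx}$ for each 2-cycle $E=\{x,gx\}$. Suppose the difference factors of a basis tensor are $E_1,\dots,E_p$, in order. Then $\Delta(g,\chi)$ acts on it by the scalar $2\sum_l(-1)^{l-1}\chi(E_l)$.

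So (8.1) says that, in every basis tensor occurring in $\xi$, each 2-cycle appears equally often in the odd and even places of the word $E_1\cdots E_p$. In particular it appears an even number of times, so the corresponding transposition fixes $\xi$.

The transpositions along the edges of $\mathbb F_2^3$ generate $S_8$. Thus $\xi$ is $S_8$-invariant. By conjugation, (8.1) holds for every fixed-point-free involution.

Relabel $X$ as $\{1,\dots,8\}$, and take
$$g=(12)(34)(56)(78),\qquad\chi=(1,1,-1,-1,0,0,0,0),$$
$$g'=(13)(24)(56)(78),\qquad\chi'=(1,-1,1,-1,0,0,0,0).$$
Put $A=(1-g)\chi$ and $A'=(1-g')\chi'$. Then
$$gg'=g'g,\qquad g'A=-Ag',\qquad gA'=-A'g,\qquad AA'+A'A=2(1-gg')\chi\chi'.$$
Terms at different positions therefore cancel in the anticommutator, and
$$\Delta(g,\chi)\Delta(g',\chi')+\Delta(g',\chi')\Delta(g,\chi)=2\Delta(gg',\chi\chi').$$
Together with $\Delta(gg',1)\xi=0$, this proves (8.1) for $gg'=(14)(23)$.

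A word in two letters, each occurring equally often in odd and even places, is trivial in $\mathbb Z_2*\mathbb Z_2$. Hence, for any projections $p$ and $q$, the vector $\xi$ is fixed by the magic matrix with blocks
$$\begin{pmatrix}p&1-p\\1-p&p\end{pmatrix}\text{ on }\{1,4\},\qquad\begin{pmatrix}q&1-q\\1-q&q\end{pmatrix}\text{ on }\{2,3\},$$
and the identity elsewhere.

Take $p$ and $q$ noncommuting. The stabilizer of $\xi$ in $S_5^+$, acting on $\{1,\dots,5\}$, then strictly contains $S_5$. By the two quoted theorems, $\xi$ is fixed by $S_5^+$, and then successively by $S_6^+$, $S_7^+$ and $S_8^+$. So $\xi\in TL_k$. ∎

## 9. Proof of Theorem C

We show by induction that a good matrix exists in every order $N\ge6$. Prime orders are covered by Corollary 7.3.

Let $N$ be composite, with least prime factor $p$. If $N/p\ge6$, apply Theorem 6.1 to a good matrix of order $N/p$. Otherwise $p\le N/p\le5$, so
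$$N\in\{6,8,9,10,15,25\}.$$
These orders are covered by Corollary 7.3 and Proposition 8.1.

For $N=2$, the $2^{k-1}$ interval partitions span $P_k(F_2)$, so $F_2$ is TL.

For $N=3$ and $N=5$, every Hadamard matrix is equivalent to $F_N$ [Ha], and $\dim P_2(F_N)=N>2$.

For $N=4$, every Hadamard matrix is equivalent to some $F_2\otimes_QF_2$ [Ha, Bu]. Its space $P_2$ contains $\delta_{i_1i_2}\otimes1\in P_2^{\rm bal}$, which is not in $TL_2$. ∎

## References

[B99] T. Banica, *Symmetries of a generic coaction*, Math. Ann. 314 (1999).

[B11] T. Banica, *Quantum permutations, Hadamard matrices, and the search for matrix models*, arXiv:1109.4888.

[B17] T. Banica, *Complex Hadamard matrices with noncommutative entries*, arXiv:1705.10264.

[B21] T. Banica, *Homogeneous quantum groups and their easiness level*, Kyoto J. Math. 61 (2021).

[BB] T. Banica and J. Bichon, *Random walk questions for linear quantum groups*, Int. Math. Res. Not. (2015).

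[BJ] D. Bisch and V. Jones, *Algebras associated to intermediate subfactors*, Invent. Math. 128 (1997).

[BN1] D. Bisch and R. Nicoara, *Subfactor symmetries of real Hadamard matrices*, arXiv:2611.25616.

[BN2] D. Bisch and R. Nicoara, *Invariants of subfactors associated to Petrescu's Hadamard matrices of order 7*, arXiv:2611.25638.

[Bj] G. Björck, *Functions of modulus 1 on $\mathbb Z_n$ whose Fourier transforms have constant modulus, and "cyclic n-roots"*, in Recent Advances in Fourier Analysis and Its Applications, Kluwer, 1990.

[BCF] M. Brannan, A. Chirvasitu and A. Freslon, *Topological generation and matrix models for quantum reflection groups*, arXiv:1808.08611.

[Bu] R. Burstein, *Group-type subfactors and Hadamard matrices*, Trans. Amer. Math. Soc. 367 (2015).

[Di] P. Diţă, *Some results on the parametrization of complex Hadamard matrices*, J. Phys. A 37 (2004).

[Ha] U. Haagerup, *Orthogonal maximal abelian ∗-subalgebras of the n×n matrices and cyclic n-roots*, in Operator Algebras and Quantum Field Theory, International Press, 1997.

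[J] V. Jones, *Planar algebras, I*, arXiv:math/9909027.

[MW] A. Munemasa and Y. Watatani, *Paires orthogonales de sous-algèbres involutives*, C. R. Acad. Sci. Paris 314 (1992).

[Or] W. Orrick, *Switching operations for Hadamard matrices*, SIAM J. Discrete Math. 22 (2008).

[Sz1] F. Szöllősi, *Parametrizing complex Hadamard matrices*, European J. Combin. 29 (2008).

[Sz2] F. Szöllősi, *Exotic complex Hadamard matrices and their equivalence*, Cryptogr. Commun. 2 (2010).

[TW] P. Tarrago and J. Wahl, *Free wreath product quantum groups and standard invariants of subfactors*, Adv. Math. 331 (2018).

[W] S. Wang, *Free products of compact quantum groups*, Comm. Math. Phys. 167 (1995).
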